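\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{property}{Property}
\def\div{\operatorname{div}}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\cH{\mathcal H}
\def\cG{\mathcal G}
\def\e{\varepsilon}
\def\ov{\overline}
\begin{document}
\title{Global uniqueness in the Calder\'on problem for the $p$-Laplace equation using CGO solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the inverse problem of Salo and Zhong for $\div(\sigma|\nabla u|^{p-2}\nabla u)=0$ in dimension $n\ge3$, for any $1<p<\infty$.

\noindent First, we prove that the Dirichlet-to-Neumann map on complex boundary values determines every smooth conductivity. No smallness, analyticity or monotonicity is assumed.

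\noindent Second, for real boundary values, we prove uniqueness for ordered conductivities and local uniqueness near every smooth conductivity.

\noindent Both parts rest on exact real solutions of complex geometrical optics type, which have no critical points. They allow us to bypass the question of unique continuation for the $p$-Laplacian.
\end{abstract}

\section{Introduction and statement of the results}
Let $\Omega\subset\R^n$, $n\ge3$, be a bounded connected open set with smooth boundary and let $1<p<\infty$. A conductivity is a real function $\sigma\in L^\infty(\Omega)$ with a positive lower bound. For $f\in C^\infty(\partial\Omega;\C)$, consider
\begin{equation}\label{eq}
\begin{cases}\div(\sigma|\nabla u|^{p-2}\nabla u)=0&\text{in }\Omega,\\ u=f&\text{on }\partial\Omega.\end{cases}
\end{equation}
The solution is the unique minimizer of $\int_\Omega\sigma|\nabla u|^p$ in $W^{1,p}(\Omega;\C)$ with trace $f$. It is real if $f$ is real. We call the minimum $E_\sigma(f)$.

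\medskip\noindent\textbf{Dirichlet-to-Neumann maps:} Following \cite{SZ}, we set
\[
\langle\Lambda^\C_\sigma f,g\rangle:=\int_\Omega\sigma|\nabla u|^{p-2}\nabla u\cdot\nabla\ov\varphi\,dx,
\]
where $\varphi\in W^{1,p}(\Omega)$ has trace $g$. Thus $E_\sigma(f)=\langle\Lambda^\C_\sigma f,f\rangle$. The restriction of this map to real $f$ is denoted by $\Lambda^\R_\sigma$.

\medskip\noindent\textbf{CGO solutions:} Put $m(\theta):=1+(p-2)\sin^2\theta$ and define functions of one variable by
\begin{equation}\label{wolff}
\theta'=-\frac{p-1}{m(\theta)},\quad\theta(0)=0,\qquad r:=\frac{p-2}{2(p-1)}\sin^2\theta,\qquad a:=e^r\cos\theta .
\end{equation}
Then $a$ is periodic and $e^{x_1}a(x_2)$ is Wolff's $p$-harmonic function \cite{Wo}. For smooth $\sigma$ and $\tau\gg1$, we construct in Theorem \ref{cgo} exact real solutions of the form
\begin{equation}\label{form}
u=e^{\tau x_1+\alpha_0(x)}\big(a(\tau x_2+\beta_0(x))+O(\tau^{-1})\big),\qquad C^{-1}\le\frac{|\nabla u|}{\tau e^{\tau x_1}}\le C .
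\end{equation}
For $p=2$ these are the real parts of the usual complex geometrical optics (CGO) solutions.

Our main result is the following.

\begin{theorem}\label{main}
Let $\sigma_1,\sigma_2\in C^\infty(\ov\Omega)$ be conductivities. If $\Lambda^\C_{\sigma_1}=\Lambda^\C_{\sigma_2}$, then $\sigma_1=\sigma_2$.
\end{theorem}

\begin{theorem}\label{real}
Let $\sigma_0\in C^\infty(\ov\Omega)$ be a conductivity.
\begin{enumerate}
\item[(a)] There is a real $f$ with the following property. If $\sigma\in L^\infty(\Omega)$ is a conductivity with $\sigma\ge\sigma_0$ or $\sigma\le\sigma_0$, and $E_\sigma(f)=E_{\sigma_0}(f)$, then $\sigma=\sigma_0$.
\item[(b)] The map $\sigma\mapsto\Lambda^\R_\sigma$ is injective on the smooth conductivities in some $C^2(\ov\Omega)$-neighborhood of $\sigma_0$.
\end{enumerate}
\end{theorem}

We do not obtain global uniqueness from $\Lambda^\R_\sigma$ alone. Part (b) uses the main theorem of the preprint \cite{O}. No other result here depends on it.

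For $p=2$, Theorem \ref{main} is the theorem of Sylvester and Uhlmann \cite{SU}. The problem for $p\ne2$ was posed by Salo and Zhong \cite{SZ}, who recovered $\sigma|_{\partial\Omega}$ from each of the two maps. The gradient on $\partial\Omega$ was recovered in \cite{Br}, and the convex hull of an inclusion in \cite{BKS,BHKS}. Guo, Kar and Salo \cite{GKS} treated ordered conductivities in the plane, and for $n\ge3$ when one of them is nearly constant. The closest work we know is that of C\^arstea and Feizmohammadi \cite{CF}. They linearize at a solution without critical points, as we do, and use real data. They obtain uniqueness for smooth $\sigma$ when $n=2$, and for real analytic $\sigma$ with one small directional derivative when $n\ge3$.

The difficulty for $n\ge3$ lies in the critical points. Without unique continuation, it is not even clear that some solution is nonconstant on a given ball. Our first contribution, the solutions \eqref{form}, settles this point. We use that $\log|\nabla u|$ is a limiting Carleman weight, in the sense of \cite{KSU}, for the equation linearized at Wolff's function. The coordinates which show this are the classical hodograph variables, and the convexification of the weight is as in \cite{KSU}.

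The solution for the second conductivity, with the same boundary values, may still have a critical set of unknown structure. Our second contribution is to exclude it. One step of the argument resembles Ikehata's enclosure method \cite{Ik}, in the form given by Sini and Yoshida \cite{SY} and by Kar and Sini \cite{KS}. There one probes with CGO solutions, derives an energy inequality, and bounds the reflected solution by a norm of the incident one over the unknown region only. The geometry of that region then plays no role. The Meyers type estimate of \cite{KS} is not available for a degenerate equation, but Proposition \ref{refl} gives a similar bound from an energy inequality.

It remains to show that a ball enclosing the unknown set cannot touch it. This is a local statement about linear equations, Theorem \ref{local}. It is related to the local data theorem of \cite{O}, which we cannot apply because it requires smooth nondegenerate coefficients everywhere. We therefore give a full proof. The idea of continuing a kernel that solves one equation in each variable comes from the cross theorems of complex analysis \cite{JP}. We believe that its use in the Calder\'on problem originates in \cite{O}, and we claim no priority for it. Carleman estimates summed over the degree of spherical harmonics appear, for transport equations, in \cite{PS}.

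Sections 2 and 3 treat complex and real data respectively. The CGO solutions are constructed in Section 4 and the local theorem is proved in Section 5. The Appendix states the results that we quote.

\section{Proof of Theorem \ref{main} for complex data}
Write $\Lambda$ and $E$ for the common map and energy. Fix a solution $u_1$ of the form \eqref{form} for $\sigma_1$, put $f:=u_1|_{\partial\Omega}$, and let $u_2$ solve \eqref{eq} for $\sigma_2$. By Property \ref{reg}, $u_2\in C^1(\ov\Omega)$. Set
\[
\Sigma:=\{x\in\ov\Omega:\nabla u_2(x)=0\},\qquad\gamma_j:=\sigma_j|\nabla u_j|^{p-2}.
\]
On $\partial\Omega$ the two solutions have the same tangential gradient and the same flux. Since $\nabla u_1\neq0$, the set $\Sigma$ is a compact subset of $\Omega$. The function $\gamma_1$ is smooth and positive on $\ov\Omega$, and so is $\gamma_2$ on $\ov\Omega\setminus\Sigma$.

We linearize in an imaginary direction, because the resulting equation is isotropic.

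\begin{lemma}\label{lin}
Let $h\in C^\infty(\partial\Omega;\R)$, and let $\div(\gamma_1\nabla v_1)=0$ in $\Omega$ with $v_1=h$ on $\partial\Omega$. There is $v_2\in H^1_{\rm loc}(\ov\Omega\setminus\Sigma)$, with trace $h$ and $|v_2|\le\max|h|$, such that
\begin{equation}\label{weak}
\int_{\Omega\setminus\Sigma}\gamma_2\nabla v_2\cdot\nabla\varphi=\int_\Omega\gamma_1\nabla v_1\cdot\nabla\varphi
\end{equation}
for all $\varphi\in C^\infty(\ov\Omega)$ vanishing near $\Sigma$, and
\begin{equation}\label{energy}
\int_{\Omega\setminus\Sigma}\gamma_2|\nabla v_2|^2\le\int_\Omega\gamma_1|\nabla v_1|^2 .
\end{equation}
\end{lemma}
\begin{proof}
\textbf{Step 1.} Let $u_j^\e$ solve \eqref{eq} for $\sigma_j$ with data $f+i\e h$, and put $v_j^\e:=\e^{-1}\operatorname{Im}u_j^\e$. Truncating the imaginary part does not increase the energy, so $|v_j^\e|\le\max|h|$. The competitor $u_1+i\e v_1$ gives $E(f+i\e h)\le E(f)+C\e^2$. We use the convexity inequality
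\[
|\xi|^p-|\eta|^p-p|\eta|^{p-2}\operatorname{Re}\big(\ov\eta\cdot(\xi-\eta)\big)\ge c(|\xi|+|\eta|)^{p-2}|\xi-\eta|^2
\]
with $\xi=\nabla u_j^\e$ and $\eta=\nabla u_j$. The linear term integrates to zero against $\sigma_j$, since $u_j$ is real and $\operatorname{Re}u^\e_j-u_j$ has zero trace. Let $O$ be a relatively open subset of $\ov\Omega$ on which $|\nabla u_j|$ has a positive lower bound, and put $\delta:=|\nabla u_j^\e-\nabla u_j|$. We obtain
\[
\int_O(1+\delta)^{p-2}\delta^2\le C_O\,\e^2 .
\]
\textbf{Step 2.} On $O_\e:=O\cap\{\delta>\e^{1/4}\}$ this gives $\int_{O_\e}(1+\delta)^p\le C\e^{3/2}$. Hence the integrals of $|\nabla v_j^\e|$ and $|\nabla u_j^\e|^{p-2}|\nabla v_j^\e|$ over $O_\e$ are $O(\e^{1/2})$. On $O\setminus O_\e$ the field $\nabla v_j^\e$ is bounded in $L^2$, and $\sigma_j|\nabla u_j^\e|^{p-2}=\gamma_j+O(\e^{1/4})$.

Choose a sequence $\e\to0$ along which $v_j^\e$ has a weak$^*$ limit $v_j^0$. Then $1_{O\setminus O_\e}\nabla v_j^\e\rightharpoonup\nabla v_j^0$ in $L^2(O)$ for every such $O$. Passing to the limit in Green's formula shows that $v_j^0$ has trace $h$. For real smooth $\varphi$ supported in $O$,
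\begin{equation}\label{limit}
\e^{-1}\operatorname{Im}\langle\Lambda(f+i\e h),\varphi|_{\partial\Omega}\rangle=\int\sigma_j|\nabla u_j^\e|^{p-2}\nabla v_j^\e\cdot\nabla\varphi\longrightarrow\int\gamma_j\nabla v_j^0\cdot\nabla\varphi .
\end{equation}
For $j=1$ we can take $O=\ov\Omega$, so $v_1^0=v_1$. With $v_2:=v_2^0$ we get \eqref{weak}. Finally,
\[
\int_\Omega\sigma_2|\nabla u_2^\e|^{p-2}|\nabla v_2^\e|^2=\e^{-1}\operatorname{Im}\langle\Lambda(f+i\e h),h\rangle\longrightarrow\int_\Omega\gamma_1|\nabla v_1|^2
\]
by \eqref{limit} with $j=1$ and $\varphi=v_1$. Weak lower semicontinuity on each $O$ gives \eqref{energy}.
\end{proof}

\begin{lemma}
The function $\gamma_1-\gamma_2$ vanishes to infinite order on $\partial\Omega$.
\end{lemma}
\begin{proof}
Let $\hat\gamma$ be smooth and positive on $\ov\Omega$ and equal to $\gamma_2$ near $\partial\Omega$. Let $\hat v$ solve $\div(\hat\gamma\nabla\hat v)=0$ with trace $h$. In a fixed collar of $\partial\Omega$, the function $v_2-\hat v$ solves this equation, has zero trace on $\partial\Omega$, and is bounded by $2\max|h|$. Its conormal derivative is therefore bounded in $C^k(\partial\Omega)$ by $C_k\max|h|$ for every $k$. By \eqref{weak}, the linear Dirichlet-to-Neumann maps of $\gamma_1$ and $\hat\gamma$ have the same full symbol. Now apply Property \ref{symb}.
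\end{proof}

\subsection{Estimate of the reflected solution}
Extend $\gamma_1$ to a smooth positive function on $\R^n$ and set $\gamma_2:=\gamma_1$ outside $\Omega$. Then $\gamma_2$ is smooth on $\R^n\setminus\Sigma$. We want to show that the compact set
\[
D:=\Sigma\cup\ov{\{x\notin\Sigma:\gamma_1(x)\ne\gamma_2(x)\}}
\]
is empty. Suppose not. Choose an open ball $B$ with $D\subset\ov B$ such that there is a point $x_0\in D\cap\partial B$.

The function $u_2-u_1$, extended by zero outside $\Omega$, solves $\div(\gamma_1\nabla\,\cdot\,)=0$ outside $\ov B$. It vanishes there by unique continuation. If $x_0\in\Omega$, it follows that $\nabla u_2(x_0)=\nabla u_1(x_0)\ne0$. So in all cases $x_0\notin\Sigma$. Fix a ball $V$ centered at $x_0$ with $\ov V\cap\Sigma=\emptyset$, and put $U:=V\setminus\ov B$. Let $B^+$ be a ball concentric with $B$ which contains $\ov\Omega\cup\ov B\cup\ov V$.

\begin{proposition}\label{refl}
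Let $v$ be a real solution of $\div(\gamma_1\nabla v)=0$ in $B^+$. There is a unique $Sv\in H^1(V)$ such that $Sv=0$ in $U$ and $\div(\gamma_2\nabla(v+Sv))=0$ in $V$. The map $S$ is linear and
\begin{equation}\label{S}
\|Sv\|_{H^1(V)}\le C\|\nabla v\|_{L^2(B)} .
\end{equation}
\end{proposition}
\begin{proof}
Uniqueness, and hence linearity, follow from unique continuation. Apply Lemma \ref{lin} with $v_1=v$, and extend $v_2$ by $v$ outside $\Omega$. By \eqref{weak}, $\div(\gamma_2\nabla v_2)=0$ in $B^+\setminus\Sigma$. Unique continuation gives $v_2=v$ in $B^+\setminus\ov B$. Cancelling the common parts in \eqref{energy}, we find
\[
\int_{B\setminus\Sigma}\gamma_2|\nabla v_2|^2\le\int_B\gamma_1|\nabla v|^2 .
\]
Put $Sv:=(v_2-v)|_V$. It vanishes in $U$, so Poincar\'e's inequality gives \eqref{S}.
\end{proof}

\noindent\textbf{End of the proof of Theorem \ref{main}.}
Extend $S$ by continuity to the closure of its domain in $H^1(B)$. Let $G$ be the Dirichlet Green function of $B^+$, with $\div(\gamma_1\nabla G(\cdot,y))=\delta_y$. It is symmetric. For $x\in U$, Property \ref{runge} shows that $G(x,\cdot)$ is an $H^1$ limit, on a ball slightly larger than $B$, of solutions in $B^+$. So we can define, for $x\neq y$,
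\[
\cG_0(x,y):=\begin{cases}G(x,y),&x\in V,\ y\in U,\\ G(x,y)+\big(SG(x,\cdot)\big)(y),&x\in U,\ y\in V.\end{cases}
\]
The two definitions agree on $U\times U$. By the approximation, $\cG_0$ solves the equation with coefficient $\gamma_2$ in $y$. It solves the equation with coefficient $\gamma_1$ in $x$, because $S$ is bounded and linear and $x\mapsto G(x,\cdot)\in H^1(B)$ is smooth on $U$. The sum of the two operators is elliptic, so $\cG_0$ is smooth.

Theorem \ref{local} now applies to $\cG:=\gamma_1(x)^{1/2}\gamma_2(y)^{1/2}\cG_0$ and $q_j:=-\gamma_j^{-1/2}\Delta\gamma_j^{1/2}$. It gives $q_1=q_2$ near $x_0$. There $\gamma_1^{1/2}$ and $\gamma_2^{1/2}$ solve the same equation, and they agree in $U$. Hence they agree near $x_0$, which contradicts $x_0\in D$.

Thus $\Sigma=\emptyset$ and $\gamma_1=\gamma_2$. Then $u_1$ and $u_2$ solve the same linear Dirichlet problem, so $u_1=u_2$. Since $\sigma_j=\gamma_j|\nabla u_j|^{2-p}$, we conclude that $\sigma_1=\sigma_2$. \qed

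\section{Proof of Theorem \ref{real} for real data}
Let $u_0$ be a solution of the form \eqref{form} for $\sigma_0$, and put $f:=u_0|_{\partial\Omega}$.

\medskip\noindent\textbf{Part (a).} If $\sigma\le\sigma_0$, then $E_\sigma(f)\le\int\sigma|\nabla u_0|^p\le E_{\sigma_0}(f)$. If $\sigma\ge\sigma_0$ and $u$ solves \eqref{eq}, then $E_{\sigma_0}(f)\le\int\sigma_0|\nabla u|^p\le E_\sigma(f)$, and equality forces $u=u_0$. In both cases $\int|\sigma-\sigma_0||\nabla u_0|^p=0$, so $\sigma=\sigma_0$.

\medskip\noindent\textbf{Part (b).} We apply the implicit function theorem in $C^{2,1/2}(\ov\Omega)$ at $u_0$. If $\sigma_1,\sigma_2$ are close to $\sigma_0$ in $C^2$, their solutions $u_1,u_2$ with data $f$ have no critical points. They are smooth if the $\sigma_j$ are. By the same theorem, the derivative of $\Lambda^\R_{\sigma_j}$ at $f$ is the linear Dirichlet-to-Neumann map of the matrix
\[
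A_j:=\sigma_j|\nabla u_j|^{p-2}\Big(I+(p-2)\frac{\nabla u_j\otimes\nabla u_j}{|\nabla u_j|^2}\Big).
\]
Define metrics $g_j$ by $A_j=(\det g_j)^{1/2}g_j^{-1}$. If $\Lambda^\R_{\sigma_1}=\Lambda^\R_{\sigma_2}$, Property \ref{aniso} gives a diffeomorphism $\Phi$ of $\ov\Omega$ which fixes $\partial\Omega$ pointwise and satisfies $\Phi^*g_2=g_1$. Each $u_j$ is $g_j$-harmonic, so $u_2\circ\Phi=u_1$. A direct computation shows that
\[
g_j+(p-2)\,|du_j|_{g_j}^{-2}\,du_j\otimes du_j
\]
is a positive multiple of the Euclidean metric. Hence $\Phi$ is conformal, and by Liouville's theorem it is a M\"obius map. It fixes a hypersurface pointwise and preserves its sides, so it is the identity. Therefore $u_1=u_2$, $A_1=A_2$ and $\sigma_1=\sigma_2$. \qed

\section{CGO solutions for the weighted $p$-Laplace equation}
\begin{theorem}\label{cgo}
Let $\sigma\in C^\infty(\ov\Omega)$ be positive. There are smooth real functions $\alpha_0,\beta_0$ such that, for all large $\tau$, the equation $\div(\sigma|\nabla u|^{p-2}\nabla u)=0$ has a solution $u\in C^\infty(\ov\Omega;\R)$ satisfying \eqref{form} on $\ov\Omega$.
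\end{theorem}

\subsection{The unperturbed problem}
Put $\kappa:=p-1$ and $z=(z_1,z_2,z'')\in\R^n$. We evaluate the functions \eqref{wolff} at $z_2$ and set
\[
W:=e^{z_1}a(z_2),\qquad X:=z_1+r,\qquad\omega:=(\cos\theta,\sin\theta,0).
\]
We have $r'=-(p-2)m^{-1}\sin\theta\cos\theta$ and $a'=e^r\sin\theta$. Hence $\nabla W=e^X\omega$ and $\div(e^{\kappa X}\omega)=0$. The $p$-Laplacian linearized at $W$ is
\[
\mathcal Lv=\div(e^{(p-2)X}A\nabla v),\qquad A:=I+(p-2)\,\omega\otimes\omega .
\]
One checks that $A\nabla X\cdot e_2=0$, $A\nabla X\cdot\nabla X=\kappa/m$ and $Ae_2\cdot e_2=m$. The shear $z\mapsto(X,z_2,z'')$ preserves volume. So in the global coordinates $(X,\theta,z'')$ we get
\begin{equation}\label{P}
P:=\frac m\kappa\,e^{-\kappa X}\mathcal L\,e^X=\partial_X^2+p\,\partial_X+\kappa(1+\partial_\theta^2)+\frac{m(\theta)}\kappa\Delta_{z''} .
\end{equation}
Norms and transposes in the next lemma refer to these coordinates.

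\begin{lemma}\label{carl}
Let $P_\tau$ be a second order operator such that the coefficients of $P_\tau-P$ are $O(\tau^{-1})$ in $C^2$, on an open subset of $\{|X|\le C_1\tau\}$. For large $\tau$ and test functions $w$ on that set,
\[
\|w\|_{L^2}\le C\tau\|P_\tau^tw\|_{L^2}.
\]
\end{lemma}
\begin{proof}
Let $\psi:=MX^2/(2\tau^2)$. The symmetric and antisymmetric parts of $e^\psi P^te^{-\psi}$ are
\[
\mathcal S=\partial_X^2+\psi'^2+p\psi'+\kappa(1+\partial_\theta^2)+\tfrac m\kappa\Delta_{z''},\qquad\mathcal A=-(p+2\psi')\partial_X-\psi''.
\]
Their commutator is $[\mathcal S,\mathcal A]=\psi''\big(-4\partial_X^2+(p+2\psi')^2\big)$. For $\tau\ge\tau(M)$ we have $|\psi'|\le1/4$, and so $\|e^\psi w\|\le2\tau M^{-1/2}\|e^\psi P^tw\|$. By uniform ellipticity,
\[
\|e^\psi w\|_{H^2}\le C\tau M^{-1/2}\|e^\psi P^tw\|_{L^2},
\]
with $C$ independent of $M$. Fix $M$ so large that $P^t_\tau-P^t$ is absorbed. Then $\psi$ is bounded uniformly in $\tau$ on the set considered.
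\end{proof}

\subsection{The perturbed problem}
\begin{proof}[Proof of Theorem \ref{cgo}]
Take concentric balls with $\ov\Omega\subset B_1\subset\subset B_2$, extend $\sigma$ smoothly and positively, and put $h:=1/\tau$.

\textbf{Step 1. Approximate solutions.} We look for
\[
u=e^{z_1}b(x,z_2),\qquad z:=(\tau x_1+\alpha(x),\ \tau x_2+\beta(x),\ \tau x''),
\]
where $b$ has the same period in $z_2$ as $a$. Here $\alpha,\beta,b$ are polynomials in $h$ with smooth real coefficients for $x\in\ov{B_2}$, and $b=a$ at $h=0$. Put
\[
\mathcal D_k:=k(e_1+h\nabla\alpha)+(e_2+h\nabla\beta)\partial_{z_2}+h\nabla_x .
\]
Then $h\nabla u=e^{z_1}\mathcal D_1b$. The normalized residual
\[
\mathcal N(u):=\frac m\kappa\,e^{-\kappa X}h^p\sigma^{-1}\div(\sigma|\nabla u|^{p-2}\nabla u)
\]
equals
\[
R(x,z_2,h):=\frac m\kappa\,e^{-\kappa r}\,(\mathcal D_\kappa+h\nabla\log\sigma)\cdot\big(|\mathcal D_1b|^{p-2}\mathcal D_1b\big).
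\]
This is a smooth function of the independent variables $x,z_2,h$ near $h=0$, because $\mathcal D_1b=e^r\omega\ne0$ at $h=0$. For $\alpha=\beta=0$ and $b=a$ we have $R=O(h)$.

Suppose $R=h^jR_j+O(h^{j+1})$ with $j\ge1$. Add $h^{j-1}\dot\alpha$, $h^{j-1}\dot\beta$ and $h^je^r\dot b$ to $\alpha$, $\beta$ and $b$. The change in $R_j$ is a linearization at $h=0$, where $x$ is only a parameter. It is therefore the change produced by perturbing $W$ to
\[
W\big(z_1+\e\nabla\dot\alpha\cdot z,\ z_2+\e\nabla\dot\beta\cdot z\big)+\e e^X\dot b
\]
with $x$ frozen. This change is $P\big(\dot b+(\nabla\dot\alpha\cdot z)\cos\theta+(\nabla\dot\beta\cdot z)\sin\theta\big)$.

The functions $z_1-X$ and $z_2+p\theta/(2\kappa)$ are periodic in $\theta$. By \eqref{P}, the change in $R_j$ is thus
\[
\kappa(1+\partial_\theta^2)\hat b+p(\partial_1\dot\alpha-\partial_2\dot\beta)\cos\theta+p(\partial_2\dot\alpha+\partial_1\dot\beta)\sin\theta,
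\]
where $\hat b-\dot b$ is a periodic function determined by $\nabla\dot\alpha$ and $\nabla\dot\beta$. We cancel the Fourier modes $\cos\theta$ and $\sin\theta$ of $R_j$ by solving an equation $(\partial_1+i\partial_2)(\dot\alpha+i\dot\beta)=F$ on $\ov{B_2}$. To do so, extend $F$ with compact support and take its Cauchy transform in $x_1+ix_2$. We cancel the other modes by the choice of $\hat b$.

By induction we obtain $u_{\rm app}$ with $R=O(h^N)$, together with all derivatives, for a fixed $N>n/2+2$.

\textbf{Step 2. The remainder is of lower order.} We use the variable $\xi=\tau x$. The map $\xi\mapsto(X,\theta,z'')$ on $\tau B_2$ and its inverse have uniformly bounded derivatives of all positive orders. Put $\mathcal F(w):=\mathcal N(u_{\rm app}+e^Xw)$.

We have $h\nabla u_{\rm app}=e^X(\omega+O(h))$, and the exponential factors cancel by homogeneity. So $\mathcal F(w)$ is a smooth function of $(\xi,w,\nabla_\xi w,\nabla_\xi^2w)$, with uniformly bounded derivatives when the last three arguments are small. Fix an integer $k>n/2$. Then $\mathcal F$ maps a fixed small ball of $H^{k+2}(\tau B_1)$ to $H^k(\tau B_1)$, with uniformly bounded second derivative, and
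\[
\|\mathcal F(0)\|_{H^k}\le C\tau^{n/2-N}.
\]

Since $\nabla_\xi=(I+O(h))\nabla_z$, the operator $P_\tau:=\mathcal F'(0)$ has the coefficients of $P$ up to $O(h)$ in every $C^j(\tau B_2)$. It has a right inverse $Q:H^k(\tau B_1)\to H^{k+2}(\tau B_1)$ of norm at most $C\tau$. Indeed, extend the right hand side to $\tau B_2$, take the solution of least $L^2$ norm given by Lemma \ref{carl} and duality, and sum the interior estimates over unit balls.

Because $\tau^{2+n/2-N}\to0$, the map $w\mapsto-Q(\mathcal F(w)-P_\tau w)$ is a contraction on a ball of radius $C\tau^{1+n/2-N}$. Its fixed point satisfies $\mathcal F(w)=0$ and is $O(\tau^{-1})$ in $C^2$. So $u=u_{\rm app}+e^Xw$ satisfies \eqref{form}, where $\alpha_0,\beta_0$ are the values of $\alpha,\beta$ at $h=0$. It is smooth in $B_1$ by elliptic regularity.
\end{proof}

\section{A local uniqueness theorem for the Schr\"odinger equation}
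\begin{theorem}\label{local}
Let $B$ be an open ball, $x_0\in\partial B$, $V$ a ball centered at $x_0$, and $U:=V\setminus\ov B$. Let $L_j:=\Delta+q_j$ with $q_j\in C^\infty(V;\R)$. Suppose that $\cG(x,y)$ is real and smooth on $(V\times U)\cup(U\times V)$ off the diagonal, and satisfies there
\begin{equation}\label{both}
L_{1,x}\cG=0,\qquad L_{2,y}\cG=0 .
\end{equation}
Suppose also that $L_1\cG(\cdot,y)=\delta_y$ in $V$ for $y\in U$. Then $q_1=q_2$ near $x_0$.
\end{theorem}

We shrink $V$, rescale, and cut off the potentials outside $V$. We may then assume that $x_0=0$, $V=B(0,1)$, $q_j\in C_c^\infty(B(0,2))$, and that $\|q_j\|_\infty$ is smaller than a dimensional constant. We also assume that $e_n$ is the inner normal of $B$ at $0$. We write $A_l\preceq c^l$ when $\limsup_lA_l^{1/l}\le c$.

The proof continues $\cG$ to the outside of a thin tube around the diagonal, and then shows that its higher multipole coefficients vanish.

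\subsection{Expansions of solutions}
Let $\cH_l$ be the space of homogeneous harmonic polynomials of degree $l$ in $z\in\R^n$, with norm $|h|^2:=(2l+n-2)\|h\|^2_{L^2(\mathbb S^{n-1})}$. On $\cH_l$ define
\[
K_j:=\partial_{z_j},\qquad Z_j:=(2l+n-2)z_j-|z|^2\partial_{z_j},\qquad R_{ij}:=z_j\partial_{z_i}-z_i\partial_{z_j}.
\]
The operator $Z_j$ maps $\cH_l$ to $\cH_{l+1}$. It is the adjoint of $K_j$, by the orthogonality of spherical harmonics of different degrees. Direct computation on $\cH_l$ gives
\begin{equation}\label{alg}
\sum_jK_j^2=0,\qquad[K_i,Z_j]=(2l+n-2)\delta_{ij}+2R_{ij},\qquad Z_nK_n=-\sum_{j<n}R_{nj}^2-l .
\end{equation}
The operators $iR_{ij}$ are Hermitian with spectrum in $[-l,l]$. In particular $\|K_j\|\le Cl$.

Let $L=\Delta+q$ be one of $L_1,L_2$. For $y\in V$ and $\lambda\in\frac12+\mathbb Z$, put $z=x-y$ and $\|w\|_\lambda^2:=\int|w|^2|z|^{-2\lambda-n}dz$. Use spherical harmonics of degree $j$ and the Fourier transform in $\log|z|$. On this space $|z|^2\Delta$ becomes multiplication by $(\lambda+i\xi-j)(\lambda+i\xi+j+n-2)$, which has modulus at least $1/4$. Since $q$ is small, $|z|^2L$ is invertible on $\R^n\setminus\{y\}$ in this norm, and
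\begin{equation}\label{inv}
\|w\|_\lambda\le5\,\||z|^2Lw\|_\lambda .
\end{equation}
Suppose $\lambda\ge-\frac12$, $\|w\|_\lambda<\infty$, and $Lw$ agrees off $y$ with a test function. A cutoff argument shows that the singularity at $y$ is removable. Then $w=O(|z|^{\lambda+1/2})$ at $y$. Since $w$ is harmonic near infinity, $w=O(|z|^{\lambda-1/2})$ there.

\begin{lemma}\label{exp}
Let $y\in V$.
\begin{enumerate}
\item[(i)] For $h\in\cH_l$ there is a unique solution $u_{h,y}$ of $Lu=0$ in $\R^n$ which is $h(z)+O(|z|^{l+1})$ at $y$ and $O(|z|^l)$ at infinity. For $r\le1$ it satisfies $\|u_{h,y}\|_{L^2(B(y,r))}\le Cr^l|h|$.
\item[(ii)] If $Lu=0$ in $B(y,\rho)$, $\rho\le1$, then $u=\sum_lu_{h_l,y}$ there. Each $h_l\in\cH_l$ is a linear function of the $l$-jet of $u$ at $y$. For $r<r'<\rho$,
\[
\|h_l\|_{L^2(\mathbb S^{n-1})}\le C_{r,r'}\,r^{-l}\|u\|_{L^2(B(y,r'))}.
\]
\item[(iii)] We have $\partial_{y_j}u_{h,y}=-u_{K_jh,y}+u_{E_jh,y}$, where the operators $E_j(y):\cH_l\to\cH_l$ and their derivatives are bounded uniformly in $l$.
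\end{enumerate}
\end{lemma}
\begin{proof}
Write $\|h\|$ for the $L^2(\mathbb S^{n-1})$ norm.

(i) Put $u_{h,y}:=h+w$, where $Lw=-qh$ and $\|w\|_{l+1/2}\le C\|q\|_\infty\|h\|$. Uniqueness follows from \eqref{inv}.

(ii) Take $\chi\in C_c^\infty(B(y,r'))$ equal to $1$ on $B(y,r)$. For $l\ge-1$ solve $Lv_l=L(\chi u)$ with
\[
\|v_l\|_{l+1/2}\le Cr^{-l}\|u\|_{L^2(B(y,r'))}.
\]
Then $v_{-1}=\chi u$, and $v_l\to0$ on compact subsets of $B(y,r)$. The solution $v_{l-1}-v_l$ is $O(|z|^l)$ at $y$ and at infinity. So it equals $u_{h_l,y}$, where $h_l$ is the Taylor term of degree $l$ of $u-\sum_{j<l}u_{h_j,y}$. On the shell $1<|z|<2$, the norm $\|u_{h_l,y}\|_{l+1/2}$ is at least $\|h_l\|/2$, because $q$ is small. This gives the estimate.

(iii) In the variable $z$ the potential is $q(y+z)$. So $w$ depends smoothly on $y$, with $\|\partial_y^\alpha w\|_{l+1/2}\le C_\alpha\|h\|$. The solution $\partial_{y_j}u_{h,y}+u_{K_jh,y}$, where the derivative is taken at fixed $x$, is $O(|z|^l)$ at $y$ and at infinity. Hence it has the form $u_{E_jh,y}$.

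For $|z|>3$, the spherical component of degree $l$ of $u_{h,y}$ is $g(y)h+|z|^{2-n-2l}h'$, with $g(y)h,h'\in\cH_l$. The angle between $\rho^{-1/2}$ and $\rho^{3/2-n-2l}$ in $L^2((3,\infty);d\rho/\rho)$ is at least $\pi/6$. The bounds for $w$ therefore give $\|g-I\|\le1/2$ and $\|\partial_y^\alpha g\|\le C_\alpha$. Comparing the terms of degree $l$ at infinity, we find $E_j=g^{-1}\partial_jg$.
\end{proof}

\subsection{Unique continuation for the multipole coefficients}
\begin{proposition}\label{ladder}
There is $s_0=s_0(n)\in(0,1)$ with the following property. Let $a_l:\{y_n<1\}\to\cH_l$, $l\ge1$, be smooth and supported in a fixed bounded subset of $\{y_n\ge0\}$. Assume that $\|a_l\|_{C^2}\preceq s_0^l$ and
\begin{equation}\label{rec}
|\Delta a_l+2Z\cdot\nabla a_{l-1}|\le C_0\big(|\nabla a_l|+|a_l|+l|a_{l-1}|\big),\qquad l\ge2 .
\end{equation}
Then $a_l=0$ in $\{y_n<1/4\}$ for all $l\ge1$.
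\end{proposition}
\begin{proof}
\textbf{Step 1. Weights.} Write $t=y_n\in[0,1]$ and let $s\in(0,\frac12)$ be small. For $0<\nu\le1$ define $r=r_\nu(t)\in(0,1)$ by $r+\nu\log r=t-\frac12$. Put
\[
\rho^\nu:=s(1+t)r,\qquad m:=\frac{(\rho^\nu)'}{\rho^\nu}=\frac1{r+\nu}+\frac1{1+t},\qquad\mu:=\frac{|m'|}{m^2}.
\]
Since $r'=r/(r+\nu)$, we have $-m'=r(r+\nu)^{-3}+(1+t)^{-2}$. It follows, uniformly in $\nu$, that
\begin{equation}\label{wts}
m\ge1,\qquad\tfrac14\le-m'\le m^2,\qquad|m^{(k)}|\le C_km^{k+1},\qquad\rho^\nu m\le8s\mu .
\end{equation}
Moreover $\rho^\nu\ge se^{-3/(2\nu)}$ on $[0,1]$, and
\begin{equation}\label{size}
\rho^\nu\le e^{-1/(4\nu)}\ \text{ if }t\le\tfrac14,\qquad\rho^\nu\ge s/4\ \text{ if }t\ge\tfrac34\text{ or }\nu=1 .
\end{equation}

Fix $\nu$, an integer $l_1$ and a small $\vartheta>0$. Choose a sequence with $\nu_l=\nu$ for $l\le l_1$, $\nu_l=1$ for large $l$, and $0\le\nu_l-\nu_{l-1}\le\vartheta/l$. Let $\rho_l,m_l,\mu_l$ correspond to $\nu_l$, and set
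\[
\Pi_l:=(\rho_1\cdots\rho_l)^{-1},\qquad w_l:=m_1+\dots+m_l,\qquad\eta_l:=\rho_l/\rho_{l-1}-1 .
\]
Since $\sum_{j\le l}|\nu_j-\nu_l|\le\vartheta l$, we have
\[
\|w_l/l-m_l\|_{C^3}+l\|m_l-m_{l-1}\|_{C^3}+l\|\eta_l\|_{C^2}\le C_\nu\vartheta .
\]
We take $\vartheta$ small, depending on $\nu$. Then $w_l$ is comparable to $lm_l$, $-w_l'$ to $\mu_lw_l^2/l$, and $\mu_l$ to $\mu_{l-1}$. Also $|w_l^{(k)}|\le Cw_lm_l^k$ for $k\le3$. The constants in these comparisons do not depend on $\nu$.

\textbf{Step 2. A Carleman estimate.} Let $\hat a_l$ be smooth, supported in a fixed compact subset of $\{0\le t<1\}$, and zero for $l<4$. Suppose that $b_l:=\Pi_l\hat a_l$ decays geometrically in $C^2$. Put
\[
|b|_l^2:=|\nabla b|^2+w_l^2|b|^2,\qquad Q_l:=l\int\mu_l|b_l|_l^2 .
\]
We claim that, if $s=s(n)$ is small,
\begin{equation}\label{C}
\sum_lQ_l\le C(n)\sum_l\big\|\Pi_{l-1}(\Delta\hat a_l+2Z\cdot\nabla\hat a_{l-1})\big\|_{L^2}^2 .
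\end{equation}
Let $d_l:=\nabla+w_le_n$, $d_l^*:=-\nabla+w_le_n$ and $d_l^2:=d_l\cdot d_l$. Set
\[
X_l:=d_{l-1}^2(\rho_lb_l),\quad Y_l:=2Z\cdot d_{l-1}b_{l-1},\quad X_l':=d_{l-1}^{*2}(\rho_lb_l),\quad Y_l':=2K\cdot d_l^*b_l .
\]
The terms on the right of \eqref{C} are $\|X_l+Y_l\|^2$, and
\begin{multline}\label{id}
\sum\|X_l+Y_l\|^2=\sum\|X'_{l-1}+Y_l'\|^2+\sum\big(\|Y_{l+1}\|^2-\|Y_l'\|^2\big)\\
+\sum\big(\|X_l\|^2-\|X_l'\|^2\big)+2\operatorname{Re}\sum\big(\langle X_l,Y_l\rangle-\langle Y_l',X_{l-1}'\rangle\big).
\end{multline}

\emph{The second sum.} We drop the index $l$. By \eqref{alg} and $[d_i^*,d_j]=-2w'\delta_{in}\delta_{jn}$,
\[
\|Z\cdot db\|^2-\|K\cdot d^*b\|^2=(2l+n-2)\|db\|^2+4\sum_{j<n}\langle w\,\partial_jR_{nj}b,b\rangle+2\int|w'||K_nb|^2 .
\]
Also $\|db\|^2\ge\int|b|_l^2$, since $w'\le0$. Take the Fourier transform in $(y_1,\dots,y_{n-1})$, with dual variable $\xi$, and put $J:=i\sum_{j<n}\xi_jR_{nj}/|\xi|$. We obtain
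\begin{multline}\label{pos}
\|Z\cdot db\|^2-\|K\cdot d^*b\|^2\ge(n-2)\int|b|_l^2\\
+\iint\Big(2l|\partial_tb|^2+2l(|\xi|-w)^2|b|^2+4w|\xi|\langle(l+J)b,b\rangle+2|w'||K_nb|^2\Big)d\xi\,dt .
\end{multline}
All terms are nonnegative, because $-l\le J\le l$. If $|\xi|/w\notin[\frac12,2]$, then $(|\xi|-w)^2\ge c(|\xi|^2+w^2)$. Otherwise we use $Z_nK_n\ge J^2-l$, which follows from \eqref{alg}. The last two terms of the integrand are then at least
\[
c\mu w^2\big\langle\big(l+J+(J^2-l)/l\big)b,b\big\rangle\ge c\mu w^2\big(\tfrac34l-1\big)|b|^2 .
\]
Hence $\|Y_{l+1}\|^2-\|Y'_l\|^2\ge cQ_l$ with $c=c(n)>0$.

\emph{The third sum.} Integration by parts gives
\[
\|d^2v\|^2-\|d^{*2}v\|^2=\int8|w'|\big(|\partial_tv|^2+w^2|v|^2\big)+2w'''|v|^2 .
\]
By \eqref{wts}, $\|X_l\|^2-\|X_l'\|^2\ge-Cl\int m_l^4\rho_l^2|b_l|^2\ge-CsQ_l$.

\emph{The fourth sum.} Since $X_l=\rho_ld_l^2b_l$, its general term is
\begin{equation}\label{cross}
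2\sum_j\langle\rho_l\,\mathcal C_jK_jb_l,b_{l-1}\rangle+\big\langle Y_l',d_{l-2}^{*2}(\eta_l\rho_{l-1}b_{l-1})\big\rangle,
\end{equation}
where $\mathcal C_j:=(d^*_{l-1,j}-m_l\delta_{jn})d_l^2-d_{l-2}^2d^*_{l,j}$. The third order terms of $\mathcal C_j$ cancel. The functions $w_l,w_{l-1},w_{l-2}$ differ by $O(m_l)$, and each derivative of a coefficient costs a factor $O(m_l)$. So the coefficient of $\partial^\alpha$ in $\mathcal C_j$ is $O(m_lw_l^{2-|\alpha|})$, and its derivative is $O(m_lw_l^{3-|\alpha|})$. After one integration by parts, the first part of \eqref{cross} is at most
\[
Cl\int\rho_lm_l\,|b_l|_l\,|b_{l-1}|_{l-1}\le Cs(Q_l+Q_{l-1}).
\]
The second part is at most $C_\nu\vartheta\,l^{-1}\|Y_l'\|\big(\|X'_{l-1}\|+Q_{l-1}^{1/2}\big)$. Since $\|Y_l'\|^2\le C_\nu lQ_l$, this is bounded by
\[
C_\nu\vartheta\big(\|X'_{l-1}+Y'_l\|^2+Q_l+Q_{l-1}\big).
\]
We insert these bounds in \eqref{id}. Choosing first $s=s(n)$ and then $\vartheta=\vartheta(\nu)$ proves \eqref{C}.

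\textbf{Step 3. Large degrees.} Put $s_0:=s/8$. Let $\chi(t)$ equal $1$ for $t\le\frac34$ and $0$ for $t\ge\frac78$. Apply \eqref{C} with $\hat a_l=\chi a_l$ for $l\ge l_0$, and $\hat a_l=0$ otherwise. The required decay holds because $\rho_l\ge s/4$ for large $l$.

For $l>l_0$, the right side of \eqref{rec} contributes at most
\[
CC_0^2\int\big(\rho_l^2|b_l|_l^2+l^2|b_{l-1}|^2\big)\le CC_0^2\,l^{-1}(Q_l+Q_{l-1}),
\]
by \eqref{wts}. This is absorbed if $l_0=l_0(n,C_0)$ is large. The terms with derivatives of $\chi$ are supported in $t\ge\frac34$, where $\Pi_l\le(4/s)^l$. Their sum is bounded independently of $\nu$. The term $l=l_0$ is at most $Ce^{3l_0/\nu}$. For $l=l_1\ge l_0$, \eqref{size} now gives
\[
e^{l/(2\nu)}\int_{t<1/4}|a_l|^2\le CQ_l\le Ce^{3l_0/\nu},
\]
with $C$ independent of $\nu$. Letting $\nu\to0$, we get $a_l=0$ in $\{t<\frac14\}$ for every $l>6l_0$.

\textbf{Step 4. Small degrees.} Suppose that $a_{l+1}=0$ in $\{t<\frac14\}$, with $l\ge1$. Then $|Z\cdot\nabla a_l|\le C|a_l|$ there. For constant $w>0$, \eqref{pos} gives
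\[
w\|e^{-wt}v\|\le\|e^{-wt}Z\cdot\nabla v\|
\]
for all test functions $v$ with values in $\cH_l$. Apply this to $a_l$, cut off just below $t=\frac14$, and let $w\to\infty$. We get $a_l=0$ in $\{t<\frac14\}$. Downward induction ends the proof.
\end{proof}

\subsection{Continuation of the kernel}
\begin{lemma}\label{chart}
There is $r_0>0$ such that the following holds for each $\delta\in(0,1)$ and all sufficiently small $\e$. If $|a|<r_0$ and $B(a,\e)\subset U$, then \eqref{both} has a smooth solution on
\[
\{(x,y):\ \e/2<|x-a|<10\e,\ \ |y-a|<(1-\delta)|x-a|\}
\]
which equals $\cG$ when $x\in U$ and when $|y-a|<\e/2$. The same holds with $x$ and $y$ exchanged.
\end{lemma}
\begin{proof}
\textbf{Step 1.} Let $A:=\{\frac12<|x|<1\}$, $A':=\{\frac58<|x|<\frac78\}$ and $a^0:=-e_n/16$. Then $B(a^0,\frac1{16})\subset U$. For $x\in A$, expand $\cG(x,\cdot)$ at $a^0$ by Lemma \ref{exp}(ii) for $L_2$. The coefficients $c_l(x)$ solve $L_1c_l=0$. Locally uniformly, $|c_l|\preceq16^l$ in $A$ and $|c_l|\preceq4^l$ in $A\cap U$. By Property \ref{ucp}, $\sup_{A'}|c_l|\preceq r_1^{-l}$ for some $r_1\in(\frac1{16},\frac14)$.

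So the series converges on $A'\times B(a^0,r_1)$. Its sum equals $\cG$ for $y$ in the connected set $U\cap B(a^0,r_1)$. Choose $r_0<\frac1{16}$ with $B(0,3r_0)\subset B(a^0,r_1)$.

\textbf{Step 2.} Now let $c_l(x)$ be the coefficients of $\cG(x,\cdot)$ at $a$. They solve $L_1c_l=0$ in $V\setminus\{a\}$. Locally uniformly, $|c_l(x)|\preceq|x-a|^{-l}$ for $0<|x-a|<\e$, and $|c_l|\preceq r_0^{-l}$ in $A'$ by Step 1.

Choose $\delta_1\in(0,1)$ with $20^{\delta_1}(1-\delta)<1$. Let $\chi=1$ on $\{\e/2\le|x-a|\le\frac34\}$, with support in an arbitrarily small neighborhood of this shell. Apply \eqref{inv} for $L_1$, centered at $a$ and with $\lambda=-(1-\delta_1)l+O(1)$, to $\chi c_l$. On the shell we obtain
\[
\big\||x-a|^{(1-\delta_1)l}c_l\big\|_{L^2}\preceq\max\{(\e/2)^{-\delta_1},r_0^{-1}\}^l=(\e/2)^{-\delta_1l}
\]
for small $\e$. By interior estimates, $|c_l(x)|\preceq((1-\delta)|x-a|)^{-l}$ locally uniformly for $\e/2<|x-a|<10\e$.

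The series $\sum_lu_{c_l(x),a}(y)$ is the required solution. It equals $\cG(x,\cdot)$ on each ball centered at $a$ on which the latter is a solution. This gives the two stated agreements. The hypotheses used are symmetric in $x$ and $y$.
\end{proof}

\noindent\textbf{End of the proof of Theorem \ref{local}.}

\textbf{Step 1. A thin tube.} Let $Y:=\{|y|<r_0/2,\ \operatorname{dist}(y,\partial B)<\e\}$. For $y\in Y$, let $\omega$ be the unit vector pointing from the center of $B$ to $y$. Put $a:=y+2\e\omega$ and $a':=y+4\e\omega$. Apply Lemma \ref{chart} at $a$, and its symmetric version at $a'$, with $\delta<\frac1{10}$. We get solutions of $L_1$ in the variable $x$ on
\[
N:=\{2\e/(1-\delta)<|x-a|<10\e\}\qquad\text{and}\qquad N':=B(a',4(1-\delta)\e).
\]
The set $N\cap N'$ is connected, and both solutions equal $\cG(\cdot,y)$ near its point $a'+\e\omega/4$. So they define one solution $k(\cdot,y)$ on $N\cup N'$.

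If $x\in B(a,10\e)$ lies in neither set, the parallelogram identity gives
\[
|x-y|^2=2|x-a|^2+8\e^2-|x-a'|^2\le C\delta\e^2 .
\]
Fix $\delta$ with $C\delta<s_0^2/4$. Then $k(\cdot,y)$ is defined near the shell $s_0\e/2\le|x-y|\le7\e$. On this shell it is the unique continuation of $\cG(\cdot,y)$ from the point above. The same centers $a,a'$ also serve for nearby $y$. So $k$ is smooth and satisfies \eqref{both}. For $y\in U$ we have $k=\cG$.

Fix $\e$ so small that the cap $\ov B\cap\{y_n\le\e/2\}$ is a compact subset of $Y$.

\textbf{Step 2. The multipole coefficients.} For a solution $u$ of $L_1u=0$ in $\R^n$, put
\[
Tu(y):=\int_{|x-y|=r}\big(u\,\partial_rk(\cdot,y)-k(\cdot,y)\,\partial_ru\big)\,dS,\qquad s_0\e/2<r<7\e .
\]
By Green's formula, $r$ is immaterial and the sphere can be kept fixed as $y$ varies slightly. Hence $L_2Tu=0$ in $Y$, and $Tu=u$ in $Y\cap U$.

Let $u_{h,y}$ now refer to $L_1$. Define real $a_l(y)\in\cH_l$ by $\langle h,a_l(y)\rangle:=(Tu_{h,y})(y)$. For $l\ge1$ these functions vanish outside $\ov B$, so they extend by zero to $\{y_n<\e/2\}$. Lemma \ref{exp}(i), (iii) and interior estimates give $\|a_l\|_{C^2}\preceq(s_0\e/2)^l$ there.

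Let $u$ be a solution of polynomial growth. By Lemma \ref{exp}(i), for each $y$ it is a finite sum $\sum_lu_{c_l(y),y}$. Write $c=(c_l)$ and $\mathbf a=(a_l)$. Then $Tu=\langle c,\mathbf a\rangle$, and $\partial_jc=(K_j-E_j)c$ by Lemma \ref{exp}(iii). The equation $L_2Tu=0$ reads
\[
\langle c,(\Delta+q_2)\mathbf a\rangle+2\sum_j\langle(K_j-E_j)c,\partial_j\mathbf a\rangle+\sum_j\big\langle\big((K_j-E_j)^2-\partial_jE_j\big)c,\mathbf a\big\rangle=0 .
\]
At a given point $c$ can be any element of $\cH_l$. Since $\sum_jK_j^2=0$ and $\|K_j\|\le Cl$, we obtain \eqref{rec}. The rescaled functions $(\e/2)^{-l}a_l(\e y/2)$ satisfy all hypotheses of Proposition \ref{ladder}. So $a_l=0$ in a fixed ball about $0$, for all $l\ge1$.

\textbf{Step 3.} In this ball $Tu=\phi u$ for all $u$ of polynomial growth, where $\phi$ is a fixed smooth function equal to $1$ in $U$. Therefore
\[
2\nabla\phi\cdot\nabla u+\big(\Delta\phi+(q_2-q_1)\phi\big)u=0 .
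\]
Taking $u=u_{h,y}$ with $h\in\cH_1$ gives $\nabla\phi(y)=0$, so $\phi=1$. Taking $h=1$ then gives $q_1(y)=q_2(y)$. \qed

\section{Appendix}
Besides standard elliptic estimates, we have used the following results.

\begin{property}[\cite{Li}]\label{reg}
If $\sigma$ is smooth on $\ov\Omega$ and $f$ is real and smooth, the solution of \eqref{eq} lies in $C^{1,\alpha}(\ov\Omega)$ for some $\alpha>0$. By Schauder theory, it is smooth up to the boundary wherever its gradient does not vanish.
\end{property}

\begin{property}[\cite{ARRV}]\label{ucp}
Let $L=\div(\gamma\nabla\,\cdot\,)+q$ on a connected open set $O$, with smooth real coefficients and $\gamma>0$. Let $O_0\subset\subset O$ be a ball and $O_1\subset\subset O$. There are $O_2\subset\subset O$, $C>0$ and $\eta\in(0,1)$ such that
\[
\|u\|_{L^\infty(O_1)}\le C\|u\|_{L^2(O_0)}^\eta\|u\|_{L^2(O_2)}^{1-\eta}
\]
whenever $Lu=0$ in $O$. In particular, unique continuation holds. Pairing with unit vectors extends the estimate to Hilbert space valued solutions.
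\end{property}

\begin{property}[\cite{La}]\label{runge}
Let $B'\subset\subset B^+$ be balls and let $\gamma$ be smooth and positive on $\ov{B^+}$. Every solution of $\div(\gamma\nabla v)=0$ near $\ov{B'}$ is a limit in $H^1(B')$ of solutions in $B^+$.
\end{property}

\begin{property}[\cite{SU2}]\label{symb}
For a positive $\gamma\in C^\infty(\ov\Omega)$, the Dirichlet-to-Neumann map of $\div(\gamma\nabla\,\cdot\,)$ is a classical pseudodifferential operator. Its full symbol determines all derivatives of $\gamma$ on $\partial\Omega$.
\end{property}

\begin{property}[\cite{O}; used only for Theorem \ref{real}(b)]\label{aniso}
Let two smooth metrics on a compact connected manifold with boundary, of dimension at least three, have the same Dirichlet-to-Neumann energy form. Then they are isometric by a diffeomorphism which fixes the boundary pointwise.
\end{property}

\end{document}
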